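# GOE level statistics for closed hyperbolic surfaces of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cut a closed hyperbolic surface of genus $r$ along $r$ disjoint geodesics into a planar surface, and reglue $n$ copies by independent uniform permutations. We prove that, barring a reflection symmetry, the Laplace eigenvalues of these covers have GOE statistics on the scale of the mean level spacing. In particular, their spacings follow the Gaudin–Mehta law. It follows that every closed hyperbolic surface has a sequence of covers, converging locally to the hyperbolic plane, with GOE local statistics at Lebesgue-typical energies above $1/4$.

## 1. Introduction

Bohigas, Giannoni and Schmit [BGS] conjectured that the eigenvalues of a generic chaotic system with time-reversal symmetry are locally distributed like those of the Gaussian Orthogonal Ensemble. The conjectured limit is the point process $\mathrm{Sine}_1$, which we normalize to have intensity one. It is ergodic under translations. It is also the limit of the eigenangles of the circular orthogonal ensemble $\mathrm{COE}(N)$, multiplied by $N/2\pi$ [Me].

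### Previous results

For hyperbolic surfaces, GOE behaviour has been proved for smooth linear statistics.

- Rudnick [Ru] obtained the GOE variance in the Weil–Petersson model, and Naud [Na] obtained it for uniformly random covers.
- Rudnick–Wigman [RW] and Maoz [Ma] proved the corresponding central limit theorems. Moy [Mo] treated variable curvature.

In these works the genus tends to infinity before the window shrinks, so the window contains unboundedly many eigenvalues. The polynomial method locates eigenvalues of random covers up to a small negative power of the degree [MPvH, HMT, KT]. None of these results reaches the mean spacing. To our knowledge, no sequence of hyperbolic surfaces was known to have GOE level spacings.

For random regular graphs of fixed degree, bulk universality was proved in 2026 by OpenAI [OAI] and by He, Huang and Wang [HHW]. Both proofs use the local law of Huang and Yau [HY], which Huang and Xu extended to random lifts [HX]. No comparable local law was available for surfaces.

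### Results

Let $X$ be a closed oriented hyperbolic surface of genus $r\ge2$. A *cut system* consists of disjoint simple closed geodesics $c_1,\dots,c_r$ with connected complement. Take $n$ copies of the cut surface and independent uniform permutations $\sigma_1,\dots,\sigma_r$ of $[n]$. Glue the left side of $c_i$ in copy $v$ to its right side in copy $\sigma_i(v)$. The result is a closed hyperbolic surface $X_n$ covering $X$. Denote its Laplace eigenvalues, in increasing order, by $\lambda_j$.

The surfaces $X_n$ converge locally to a planar cover $\hat X$ whose deck group $F$ is free of rank $r$. The functions $n^{-1}\#\{j:\lambda_j\le\lambda\}$ converge weakly to the integrated density of states $\mathsf N$ of $\hat X$.

By Koebe's retrosection theorem, $\hat X$ is conformally $\hat{\mathbb C}\setminus\mathcal L$, with $F$ acting as a Schottky group with limit set $\mathcal L$. Call the cut system *non-Fuchsian* if $\mathcal L$ is not contained in a circle.

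If $\mathcal L$ lies in a circle, reflection in that circle descends to an isometry of $X$ and of every $X_n$, and splits the spectrum in two. In particular, every cut system on a surface without orientation-reversing isometries is non-Fuchsian.

**Theorem 1.** *Suppose the cut system is non-Fuchsian. There is a nonempty open set $\mathcal U\subset\operatorname{spec}(\hat X)$, of full Lebesgue measure in $\operatorname{spec}(\hat X)$, on which $\mathsf N$ has a positive analytic density $\rho$ and the following holds. For every compact interval $I\subset\mathcal U$ of positive length and every bounded, vaguely continuous function $\mathcal F$ of point configurations,*
$$\frac1{|I|}\int_I\mathcal F\Big(\sum_j\delta_{n\rho(E)(\lambda_j-E)}\Big)\,dE\longrightarrow\mathbb E\,\mathcal F(\mathrm{Sine}_1)\quad\text{in probability.}\tag{1.1}$$
*Moreover, the empirical distribution of the spacings $n\rho(\lambda_j)(\lambda_{j+1}-\lambda_j)$, $\lambda_j\in I$, converges in probability to the GOE spacing distribution.*

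**Theorem 2.** *Let $X$ be any closed oriented hyperbolic surface.*

1. *For all $\Lambda>1/4$ and $\varepsilon>0$, there is a non-Fuchsian cut system with $|[1/4,\Lambda]\setminus\mathcal U|<\varepsilon$.*
2. *There are connected finite covers $Y_k$ of $X$, converging to $\mathbb H^2$ in the Benjamini–Schramm sense, and positive functions $\varrho_k$, with the following property. If $E$ is uniform on any fixed compact interval in $[1/4,\infty)$, then $\sum_j\delta_{\varrho_k(E)(\lambda_j(Y_k)-E)}$ converges in law to $\mathrm{Sine}_1$.*

**Scope.** Our covers factor through a free quotient of $\pi_1X$, as in [LM]. We do not treat the uniform measure on all covers, or the high-energy limit on a fixed surface. The statements are averaged over energy. We do not exclude singular spectrum on the closed null set $\operatorname{spec}(\hat X)\setminus\mathcal U$.

### Method

Section 3 shows that $\hat X$ has no hidden symmetries, by continuing analytically to energy $0$, where the question is conformal.

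Section 4 proves Gaussianity of eigenfunctions by the entropy method of Backhausz and Szegedy [BS]; see also [Bo, DM]. Resolvent-shaped noise is also used in [OAI, HHW]. The new difficulty is that the data on a cut are infinite-dimensional.

Section 5 deduces a local law *from* Gaussianity, by stopping a Brownian motion in the spectral parameter.

Section 6 combines a switching with rotations of the Gaussian data, an idea of [OAI, HHW], to produce the circular ensemble exactly. The eigenvalues are then recovered from large matrix corners, as in [BO].

## 2. Reduction to an operator on a graph

Let $S$ be the set of $d=2r$ generators of $F$ and their inverses, and write $\bar s=s^{-1}$. Regard $F$ as a tree with root $o$ and edges $\{x,xs\}$. The permutations define a right action of $F$ on $[n]$.

Removing thin collars around the $c_i$ leaves a surface $P$ with boundary circles $C_s$, $s\in S$. For a right $F$-set $V$, the cover $X_V$ consists of copies $P_v$, with a collar joining $C_s\subset P_v$ to $C_{\bar s}\subset P_{vs}$. In $\hat X=X_F$, the *branch $s$* at $x$ is the part beyond the circle $C_s\subset P_x$.

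Put $\mathfrak h=\bigoplus_s\mathfrak h_s$, where $\mathfrak h_s=H^{1/2}(C_s)$, and let $p_s$ be the projections. We use a rotation-invariant real inner product $\langle\cdot,\cdot\rangle$, extended bilinearly. Let $\gamma:H^1(X_V)\to\ell^2(V;\mathfrak h)$ be restriction to the circles, and let $R(z)=(\Delta-z)^{-1}$. We always exclude the discrete set of Dirichlet eigenvalues of $P$ and of the collars.

Extend $u\in\ell^2(V;\mathfrak h)$ to a solution $\tilde u$ of $(\Delta-z)\tilde u=0$ off the circles. The form $\int(\nabla\tilde u\cdot\nabla\tilde u-z\tilde u^2)$ defines the Dirichlet-to-Neumann operator
$$(H(z)u)(v)=a_0(z)u(v)+\sum_sa_s(z)u(vs),\qquad G(z):=H(z)^{-1}=\gamma R(z)\gamma^T.\tag{2.1}$$
We use the following standard consequences of elliptic regularity and unique continuation.

- **(F1)** The coefficients are analytic in $z$ and real for real $z$. They satisfy $a_0^T=a_0$ and $a_s^T=a_{\bar s}$. Also $\operatorname{Im}H(z)\le0$ when $\operatorname{Im}z\ge0$.
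- **(F2)** The operator $a_s=p_sa_sp_{\bar s}$ is smoothing and injective on $\mathfrak h_{\bar s}$. The metric is rotation invariant near each circle, so $a_0$ is a Fourier multiplier plus a smoothing operator. Its off-diagonal blocks are nonzero.
- **(F3)** Let $\Theta=(1-\partial^2)^{1/8}$ on the circles. The $v$-component of $\Theta\gamma(\Delta+1)^{-1}$ is Hilbert–Schmidt on $L^2$, uniformly in $V$ and $v$.

Deleting a set $\Lambda$ of vertices imposes Dirichlet conditions. The resulting Green function $G^{(\Lambda)}$ again has the form (2.1), and
$$G|_\Lambda=(H|_\Lambda-\Sigma^\Lambda)^{-1},\qquad \Sigma^\Lambda=H_{\Lambda\Lambda^c}G^{(\Lambda)}H_{\Lambda^c\Lambda}.\tag{2.2}$$
The self-energy $\Sigma^\Lambda$ is a matrix indexed by the *leads* of $\Lambda$, that is, the edges leaving it.

On the tree, write $\hat G$ for $G$, and set $\hat G_o=\hat G(o,o)$, $g_s=\hat G^{(o)}(s,s)$ and $\hat\Sigma_s=a_sg_sa_{\bar s}$. Then
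$$g_s=\Big(a_0-\sum_{t\ne\bar s}a_tg_ta_{\bar t}\Big)^{-1},\qquad\hat G_o=\Big(a_0-\sum_s\hat\Sigma_s\Big)^{-1}.\tag{2.3}$$

Define compact transfer operators (compare [KS]) by
$$T_{ts}=-p_tg_sa_{\bar s}:\mathfrak h_s\to\mathfrak h_t\quad(t\neq\bar s).$$
For a reduced word $w=t_1\cdots t_R$, put $T_w=T_{t_Rt_{R-1}}\cdots T_{t_2t_1}$. The *outgoing solution* $u_f$ on the branch $s$, with boundary value $f\in\mathfrak h_s$, has traces $T_wf$ on the successive circles. Off the spectrum it is the $L^2$ solution. In particular, if $xt$ is reduced with first letter $s$, then
$$p_t\hat G(x,o)=T_{xt}\,p_s\hat G_o.\tag{2.4}$$

## 3. The infinite cover

Since $F$ is nonamenable, $\lambda_*=\inf\operatorname{spec}(\hat X)>0$ [Br].

### 3.1 Regular energies

**Lemma 3.1.** *There is an open set $\mathcal R\subset\mathbb R$ of full measure such that, for $E\in\mathcal R$:*

1. *$g_s$ and $\hat G_o$ continue analytically from above to a disc around $E$, as invertible operators;*
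2. *$(g_s(E))_s$ is an isolated solution of (2.3);*
3. *each block of $(H(E)-i\eta)^{-1}$, on $F$ or on a branch, is within $O(\eta)$ of the corresponding Green function at $E+i0$.*

*Proof.* By (F3) and the resolvent identity, $g_s$ and $\hat G_o$ have the form $A_0(z)+(z+1)^2A(\Delta-z)^{-1}A^*$, with $A_0$ entire and $A$ Hilbert–Schmidt. Such functions have nontangential norm limits almost everywhere, by the Birman–Entina theorem [Ya, Ch. 6]. The limits satisfy (2.3).

The linearization of the first equation in (2.3) is $1-\mathcal S$, where
$$(\mathcal S\delta)_s=\sum_{t\ne\bar s}g_sa_t\delta_ta_{\bar t}g_s.$$
The map $\mathcal S$ is compact, takes values in the Hilbert–Schmidt operators, and is trace class on them. For $\operatorname{Im}z>0$ we have $\|\mathcal S^R\|\to0$, because its coefficients are blocks of a branch resolvent, whose norms are square summable. So $\det(1-\mathcal S)$ does not vanish there. By the Lusin–Privalov theorem its boundary value is nonzero almost everywhere.

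At such an $E$, replace $a_0$ by $a_0-\omega$. The implicit function theorem gives a locally unique solution of (2.3), analytic in $(z,\omega)$ near $(E,0)$. It agrees with the branch Green function of $H(z)-\omega$ when $z$ is just above $E$ and $\omega$ is sufficiently small. By analytic continuation it agrees whenever $\operatorname{Im}z\ge0$ and $\operatorname{Im}\omega>0$, and also for $\operatorname{Im}z>0$, $\omega=0$. All three claims follow. ∎

For $E\in\mathcal R$, the kernel $\operatorname{Im}R(E+i\eta)$ on $\hat X$ converges locally to a smooth positive semidefinite kernel $K_E$. Its restriction to the circles is $\operatorname{Im}\hat G(E)$. Its reproducing kernel Hilbert space $\mathcal H_E$ consists of solutions of $\Delta u=Eu$ and is a unitary representation of $F$.

Let $\tau$ denote the trace over a fundamental domain. On $\mathcal R$, the function $\mathsf N$ has the analytic density $\rho(E)=\tau(K_E)/\pi$. On each component of $\mathcal R$, either $\rho$ has isolated zeros or the component misses the spectrum.

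### 3.2 Irreducibility of the transfer operators

Let $\mathcal A(z)$ be the algebra generated by the $p_s$ and the $T_{ts}(z)$. Call $z$ *reducible* if $\mathcal A(z)$ has a nontrivial closed invariant subspace in $\mathfrak h$.

Fix $E\in\mathcal R$. Let $D$ be the union of the upper half-plane and small discs around $0$ and $E$.

**Lemma 3.2.** *For $z$ in a compact subset of $D$, there is $c>0$ such that $\max_{t,s}\|T_{ts}|_W\|\ge c$ for every nonzero invariant subspace $W$. The same holds for the transposed algebra.*

*Proof.* We first show that no nonzero solution of $\Delta u=zu$ on a branch decays faster than a fixed exponential rate.

Let $h$ be the positive Green function at energy $\lambda_*/2$, with pole outside the branch, and put $\varphi=-\log h$. Then $\operatorname{div}\nabla\varphi=\lambda_*/2+|\nabla\varphi|^2$ and $\varphi\to\infty$. By Harnack's inequality, $\nabla\varphi$ is bounded. For large $k$, the Bochner–Kodaira inequality gives
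$$\|e^{k\varphi}\bar\partial v\|\ge c\sqrt k\,\|e^{k\varphi}v\|$$
for compactly supported functions and $(1,0)$-forms $v$. Adding the uniformly Lipschitz function $\min(\varphi,L)$ to the exponent reduces $c\sqrt k$ by only $O(1)$. Apply this to both first-order factors of $\Delta$. We obtain $k_0$, depending only on a bound for $|z|$, such that
$$\|e^{k\varphi+\min(\varphi,L)}(\Delta-z)v\|\ge\|e^{k\varphi+\min(\varphi,L)}v\|\qquad(k\ge k_0,\ L>0).$$

Suppose $e^{k_0\varphi}u\in L^2$. Take $v=\chi u$, where $\chi$ vanishes near the boundary and equals $1$ outside a compact set $B$. This choice is justified by cutting off at infinity and using elliptic estimates. Letting $L\to\infty$ gives $e^{(k_0+1)\varphi}u\in L^2$. By induction, $\|e^{k\varphi}\chi u\|\le Ce^{k\max_B\varphi}$ for arbitrarily large $k$. So $u$ vanishes where $\varphi>\max_B\varphi$, and hence everywhere.

If all $\|T_{ts}|_W\|$ are small and $f\in p_sW$, this applies to $u_f$, so $f=0$.

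For the transposed algebra, take $\phi\in p_tW$. By the transpose of (2.4), the solution with traces $\hat G(\cdot,o)\phi$ decays as fast on the branches other than $t$. It therefore vanishes there, and on $P_o$ by unique continuation. Thus $\hat G_o\phi=0$, and $\phi=0$. ∎

**Lemma 3.3.** *The point $z=0$ is irreducible.*

*Proof.* At $z=0$, outgoing solutions are harmonic functions tending to zero at infinity. A branch is conformally $\mathcal D\setminus\mathcal L$, with $\mathcal D$ a Jordan domain. Let $u_1>0$ be the outgoing solution with boundary value $1$. By the maximum principle and Harnack's inequality, the oscillation of $u_f/u_1$ shrinks by a fixed factor from each sub-branch to the next. So $u_f/u_1$ extends continuously to the ends.

*Claim: if this extension is zero, then $f=0$.* We may take $f$ real. For $\varepsilon>0$, the functions $\varepsilon u_1\pm u_f$ are nonnegative near $\mathcal L\cap\mathcal D$, zero on it, and harmonic elsewhere. They are therefore subharmonic in $\mathcal D$. Letting $\varepsilon\to0$ shows that $u_f$ is harmonic in $\mathcal D$ and vanishes on $\mathcal L\cap\mathcal D$.

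If $u_f\neq0$, then $\mathcal L$ lies on a smooth curve near some fixed point of an element of $F$, since such points are dense in the perfect set $\mathcal L$. Normalize that element to $x\mapsto\kappa x$, with $|\kappa|<1$ and the fixed point at $0$. For $x,x'\in\mathcal L\setminus\{0,\infty\}$, the points $\kappa^jx$ and $\kappa^jx'$ approach $0$ along the curve. Hence $x/x'$ is real, and $\mathcal L$ lies in a circle. This contradiction proves the claim.

For each end $\xi$ there is, up to scale, exactly one positive harmonic function $k_\xi$ that is outgoing on all branches not containing $\xi$. Uniqueness follows from the same contraction of oscillations. Any normalized sequence of positive outgoing solutions whose sources tend to $\xi$ converges to $k_\xi$. This includes Green functions with poles tending to $\xi$.

Let $W\neq0$ be closed and invariant, and take $0\ne f\in p_sW$. By the claim, $u_f/u_1$ has a nonzero limit at some end. Follow that end for a long time. Then continue the word so that it ends in a given letter $t$ and so that, seen from its last vertex, the starting point lies far towards a given end $\xi$ outside the branch $t$. Normalizing $T_wf$ and passing to the limit gives $k_\xi|_{C_t}\in W$.

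Now let $\phi\in\mathfrak h_t$ annihilate $W$. The potential $R(0)\gamma^T\phi$, divided by the Green function with a fixed pole, tends to a multiple of $\langle\phi,k_\xi\rangle=0$ at each such $\xi$. By the claim, this potential vanishes on every branch other than $t$. As in Lemma 3.2, $\phi=0$. So $W=\mathfrak h$. ∎

**Lemma 3.4.** *The reducible points form a discrete subset of $D$.*

*Proof.* Let $z_k\to z_*$ be distinct reducible points, with invariant subspaces $W_k$. By Lemma 3.2 and compactness of the $T_{ts}$, along a subsequence there are $x_k\in W_k$ and $y_k\in W_k^\perp$ with nonzero limits $x$ and $y$. Then $\langle y,\mathcal A(z_*)x\rangle=0$, so $z_*$ is reducible.

By Lemma 3.2, every nonzero closed invariant subspace at $z_*$ meets a fixed compact set not containing $0$. So Zorn's lemma gives a minimal one inside $\overline{\mathcal A(z_*)x}$. Lomonosov's lemma [Lo] says that if an algebra is transitive and $T\ne0$ is compact, then $AT$ has eigenvalue $1$ for some $A$ in the algebra. Hence some compact element of $\mathcal A(z_*)$ has eigenvalue $1$ on the minimal subspace.

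Extend this element analytically in $z$, as the same polynomial in the generators. Let $Q(z)$ be its finite-rank Riesz projection near $1$. It preserves closed invariant subspaces, and $Q(z_*)\mathcal A(z_*)x\ne0$. So $W_k\cap\operatorname{Ran}Q(z_k)\ne0$ for large $k$. Construct $Q'(z)$ in the same way for the transposed algebra and $W_k^\perp$.

The triples
$$(z,[x],[y]),\qquad x\in\operatorname{Ran}Q(z),\quad y\in\operatorname{Ran}Q'(z),\quad\langle y,\mathcal A(z)x\rangle=0,$$
form an analytic set that is proper over a disc around $z_*$. By Remmert's theorem its image is analytic. The image contains the $z_k$, so it is the whole disc.

Thus the accumulation points of reducible points form an open and closed set of reducible points. By Lemma 3.3 this set is empty. ∎

Define
$$\mathcal U=\{E\in\mathcal R:\ \rho(E)>0,\ E\text{ irreducible}\}.$$
This set is open and has full measure in the spectrum.

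### 3.3 Flux and invariant kernels

Fix $E\in\mathcal U$. Put $q_s=\operatorname{Im}\hat\Sigma_s\ge0$, and write $q(f)=\langle\bar f,q_sf\rangle$ for $f\in\mathfrak h_s$. Taking imaginary parts in (2.3) gives
$$q(f)=\sum_{t\ne\bar s}q(T_{ts}f),\qquad \mathsf C:=\operatorname{Im}\hat G_o=\hat G_o\Big(\bigoplus_sq_s\Big)\hat G_o^*.\tag{3.1}$$

**Lemma 3.5.**

1. *Each $q_s$ is injective on $\mathfrak h_s$, and $\mathsf C$ is injective.*
2. *$\|T_w\|\le C\theta^{|w|}$ for some $\theta<1$.*
3. *If Hermitian forms $0\le k_s\le Cq_s$ satisfy the first identity in (3.1), then $k$ is a multiple of $q$.*

*Proof.* (1) The kernel of $q$ is invariant, and $q\neq0$ because $\rho(E)>0$.

(2) Let $M\ge1$ bound the norms of the $T_{ts}$. Choose $c$ with $cM<1$ and $dc^2<1$. Call a step $f\mapsto T_{ts}f$ *slow* if $\|T_{ts}f\|\ge c\|f\|$. After a slow step, the normalized vector lies in a fixed compact set $\mathcal C$ of unit vectors.

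Each $T_{ts}$ is injective, by unique continuation. So on $\mathcal C$, both $q(f)$ and all $q(T_{ts}f)$ are bounded below. By (3.1), $q$ never increases along a word, and the step after a slow step reduces it by a fixed factor.

If at least half the steps are slow, then $q$ is exponentially small just after the last slow step. So is the norm, which only decreases afterwards. Otherwise the norm is at most $C(cM)^{|w|/2}\|f\|$.

(3) Subtract the largest multiple of $q$ that leaves $k\ge0$. If the remainder is nonzero, it is injective by irreducibility, so $k\ge\varepsilon q$ on $\mathcal C$. Iterate (3.1) for both forms, stopping each word at its first slow step. The unstopped words of length $R$ contribute $O((dc^2)^R)$. Hence $k\ge\varepsilon q$ everywhere, contradicting maximality. ∎

**Lemma 3.6.** *For almost every $E\in\mathcal U$, the representation $\mathcal H_E$ is irreducible.*

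*Proof.* For $f\in C_c^\infty(\hat X)$, let $b$ be the sum of the $F$-translates of $f\otimes\bar f$. We claim that, locally,
$$\eta R(E+i\eta)\,b\,R(E+i\eta)^*\longrightarrow\beta(E)K_E,\qquad\beta(E)=\tau(bK_E)/\tau(K_E).\tag{3.2}$$
The left side lies between $0$ and $\|b\|\operatorname{Im}R$. So it has subsequential limits $K$, locally in trace norm, which are invariant and satisfy $0\le K\le\|b\|K_E$.

Consider the incoming amplitudes $\zeta_s(x)=a_su(xs)+\hat\Sigma_su(x)$. If $H(E)u=0$, then (2.3) gives
$$u(o)=-\hat G_o\sum_s\zeta_s(o),\qquad\zeta_s(o)=\sum_{t\ne\bar s}T_{ts}^T\zeta_t(s).$$
For $u=\gamma R(z)f'$, the amplitude $\zeta_s(o)$, formed at $z$, vanishes unless $f'$ meets the branch $s$. Only finitely many translates of $f$ meet two branches, and they contribute $O(\eta)$ to (3.2). Hence the $\zeta_s(o)$ are uncorrelated under the covariance $K$.

Their covariances therefore satisfy the hypothesis of Lemma 3.5(3). Under $K_E$ they equal $q_s$, by (3.1). So $K$ equals a multiple of $K_E$ on $\partial P_o$. The same holds everywhere, because an element of $\mathcal H_E$ vanishing on $\partial P_o$ is zero. Taking $\tau$ identifies the multiple and proves (3.2).

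Let $I\subset\mathcal U$ be a compact interval and let $\chi$ be continuous and supported in $I$. The operators $\pi^{-1}\int\chi(E)\,\eta RbR^*\,dE$ are uniformly bounded. By (3.2) they converge weakly to $(\chi\beta)(\Delta)$. If a bounded operator $A=1_I(\Delta)A$ commutes with $F$ and $\Delta$, cyclicity of $\tau$ gives
$$\tau(bA\chi(\Delta))=\tau\big(A\,(\chi\beta)(\Delta)\big).$$
If $A$ is also $\tau$-orthogonal to all functions of $\Delta$, the left side vanishes for every $f$ and $\chi$. Hence $A=0$.

So on the range of $1_I(\Delta)$, the functions of $\Delta$ form a maximal abelian subalgebra of the commutant of $F$. By Mautner's theorem [Di, §8.5], almost every component $\mathcal H_E$ of the corresponding direct integral is irreducible. ∎

Call these energies *generic*. At a generic energy we have:

> **(K)** A random $F$-invariant kernel $K\ge0$ with $\mathbb EK\le C\operatorname{Im}\hat G(E)$ is almost surely a multiple of $\operatorname{Im}\hat G(E)$.

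Indeed, Schur's lemma applies to $\mathbb E[K1_A]$ for every event $A$.

## 4. Gaussian waves

The *empirical law* of $u:[n]\to\mathfrak h^k$ is the law of $(u(vx))_{x\in F}$ for uniform $v\in[n]$.

**Proposition 4.1.** *Let $E\in\mathcal U$. Let $u^{(n)}:[n]\to\mathfrak h^k$ be real random functions, depending arbitrarily on $\sigma$, with $\|u^{(n)}\|^2/n$ tight. Suppose their empirical laws converge in distribution to a random law $\nu$. Almost surely, if the second-moment kernel of $\nu$ is at most $C\operatorname{Im}\hat G(E)\otimes I_k$ for some $C$, then $\nu$ is Gaussian.*

*Proof.* Fix such a $\nu$ in the support of the limit. We may assume there is $L$ such that, for each neighbourhood of $\nu$, with probability bounded below along a subsequence, some $u$ with $\|u\|^2\le Ln$ has its empirical law in that neighbourhood.

On the tree, $u$ will have law $\nu$. The domination hypothesis gives $H(E)u=0$. We suppress the factor $I_k$.

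**Step 1: the noise.** Let $\eta$ be small. By (F2) there is a Fourier projection $\Pi$, of rank $m=\eta^{-o(1)}$ with $m\to\infty$, such that
$$\|[\Pi,a_0]\|+\sum_s\|a_s-\Pi a_s\Pi\|\le\eta^{10}.$$
Put $H'=\Pi H(E)\Pi$ and replace $u$ by $\Pi u$. Primes denote quantities associated with $H'-i\eta$. Let $w$ be an independent real Gaussian field with covariance
$$\mathcal N=\eta(H'^2+\eta^2)^{-1}\ge c\eta.$$
For finite $\Lambda\subset F$, write $|x|_\Lambda^2=\langle x,(\mathcal N|_\Lambda)^{-1}x\rangle$.

By Lemma 3.1(3), on an edge $e$ we have $\Pi\operatorname{Im}\hat G(E)\Pi\le\mathcal N+O(\eta)\le C\mathcal N$. Hence, for every linear functional $\alpha$ of the values on $e$,
$$\|\alpha(u)\|_2\le C\|\alpha(w)\|_2,\qquad\mathbb E|u|_e^2\le Cm,\qquad\eta^{-1}\mathbb E\|((H'-i\eta)u)(o)\|^2\le C\eta.\tag{4.1}$$

Call a finite subtree *full* if it contains an edge and each vertex has degree $1$ or $d$ in it. For a leaf $y=vs$ attached to $v$, put $e_y=\{v,y\}$ and
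$$\xi_y(x)=x(y)+g'_sa'_{\bar s}x(v),\qquad\hat\xi_y=(\operatorname{Im}g'_s)^{-1/2}\xi_y.$$
For full $\Lambda$,
$$|x|_\Lambda^2=\sum_{y\text{ leaf}}\|\hat\xi_y(x)\|^2+\eta^{-1}\sum_{v\text{ interior}}\|((H'-i\eta)x)(v)\|^2.\tag{4.2}$$
To see this, note that $\mathcal N$ is the Hermitian covariance of $x=\sqrt\eta\,(H'-i\eta)^{-1}f$, where $f$ is white noise. For this field, $\xi_y(x)$ is the value at $y$ of the branch resolvent applied to $\sqrt\eta f$. So the coordinates on the right of (4.2) are orthonormal, and there are exactly $m|\Lambda|$ of them.

**Step 2: an information inequality.** Put $Y^t=w+\sqrt t\,u$ and $Y=Y^1$. Let $h$ denote differential entropy, and let
$$\mathcal I(\Lambda)=h(Y_\Lambda)-h(w_\Lambda)$$
be the mutual information between $u$ and $Y_\Lambda$. Let $B_R$ be the ball of radius $R$ in $F$, and put $A_{R,s}=B_R\cup sB_R$. We claim that
$$\mathcal I(B_{R+1})\ge\tfrac12\sum_s\mathcal I(A_{R,s}).\tag{4.3}$$
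Set $h_0=\frac12\tau\log(2\pi e\mathcal N)$, where $\tau$ is now the trace of the $(o,o)$ block.

On the finite graph, add to $u$ the Gaussian field with covariance $\eta(H'^2+\eta^2)^{-1}$. Approximating functions of $H'$ by polynomials shows two things. The empirical law of the sum is close to the law of $Y$, and the noise has entropy $n(h_0+o(1))$. So, with probability bounded below, the vectors of norm $O(\sqrt n)$ whose empirical law is near that of $Y$ occupy volume at least $e^{n(h_0-o(1))}$.

Quantize vertex values into cubes of side $\delta$ inside a large box, with one extra symbol for its complement. Within the ball of radius $O(\sqrt n)$, each relevant labelling accounts for volume at most $\delta^{mn}e^{\varepsilon n}$. Here $\varepsilon\to0$ as the box grows and the neighbourhood shrinks.

We bound the expected number of these labellings, writing $\mathrm H$ for Shannon entropy of the quantized field.

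- Patterns on $B_{R+1}$ with the required frequencies can be prescribed at the $n$ vertices in $e^{n(\mathrm H(B_{R+1})+o(1))}$ ways.
- The permutation of a generator $s$ matches these patterns on the overlaps $A_{R,s}$ with probability at most $e^{-n(\mathrm H(A_{R,s})-o(1))}$.

Comparing with the volume gives
$$\mathrm H(B_{R+1})-\tfrac12\sum_s\mathrm H(A_{R,s})\ge h_0-m\log\delta-\varepsilon.$$
Let the box grow and then let $\delta\to0$. Since $|B_{R+1}|-\frac12\sum_s|A_{R,s}|=1$, we obtain
$$h(Y_{B_{R+1}})-\tfrac12\sum_sh(Y_{A_{R,s}})\ge h_0.$$

For $w$ in place of $Y$ this is an equality. Indeed, the leaf terms of (4.2) cancel in the sum over translates, so
$$\sum_{v\in F}\Big(|x|_{vB_{R+1}}^2-\tfrac12\sum_s|x|_{vA_{R,s}}^2\Big)=\langle x,\mathcal N^{-1}x\rangle.$$
With $H'$ held fixed, both sides of the asserted equality thus have $\eta$-derivative $\frac12\tau(\mathcal N^{-1}\partial_\eta\mathcal N)$. Their difference tends to $0$ as $\eta\to\infty$. Subtracting the equality from the inequality proves (4.3).

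**Step 3: one edge suffices to estimate $\xi_y$.** For full $\Lambda$, set
$$\delta_\Lambda(t)=\sum_{y\text{ leaf}}\mathbb E\big\|\mathbb E[\hat\xi_y(u)\mid Y^t_\Lambda]-\mathbb E[\hat\xi_y(u)\mid Y^t_{e_y}]\big\|^2,$$
$$J(\Lambda)=2\mathcal I(\Lambda)-\sum_{y\text{ leaf}}\int_0^1\mathbb E\big\|\hat\xi_y(u)-\mathbb E[\hat\xi_y(u)\mid Y^t_{e_y}]\big\|^2dt.$$
The identity of Guo, Shamai and Verdú [GSV] states that
$$2\mathcal I(\Lambda)=\int_0^1\mathbb E\big|u-\mathbb E[u\mid Y_\Lambda^t]\big|_\Lambda^2\,dt.$$
With (4.1) and (4.2), it shows that $J$ vanishes on edges and that
$$J(\Lambda)\le C\eta|\Lambda|-\int_0^1\delta_\Lambda(t)\,dt.\tag{4.4}$$

If two full subtrees share an edge, then
$$J(\Lambda\cup\Lambda')+J(\Lambda\cap\Lambda')\le J(\Lambda)+J(\Lambda').$$
This holds because $h(Y_\Lambda)$ is submodular, the leaf terms match, and $w$ is Markov by (4.2).

Put $J_R=\frac12\sum_sJ(A_{R,s})$. By (4.3), $J(B_{R+1})\ge J_R$. For $R\geq1$, submodularity gives $J(B_{R+1})\le2J_R-(d-1)J(B_R)$. Hence $J(B_{R+1})\ge(d-1)J(B_R)$. Since $J(B_1)\ge J_0=0$, all $J(B_R)$ are nonnegative.

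A full $\Lambda\subset B_R$ can be enlarged to $B_R$ by adding stars one at a time. Each star increases $J$ by at most $C\eta$. Thus $J(\Lambda)\ge-Cd^R\eta$, and (4.4) gives $\int_0^1\delta_\Lambda\le Cd^R\eta$.

Fix $e=\{o,s\}$ and $R=\lfloor\log(1/\eta)/(2\log d)\rfloor$. Let $\Lambda$ consist of $s$ and the vertices of $B_R$ outside the branch $s$. Choose $t\in[m^{-2},2m^{-2}]$ with
$$\delta_\Lambda(t)\le Cm^2\eta^{1/2}.\tag{4.5}$$
From now on $Y=Y^t$. We write $\approx$ for equality up to $O(\eta^c)$ in $L^2$, for some $c>0$.

**Step 4: certain posterior means are affine in the noise.** For fixed real $b$, define
$$\beta(x)=\big\langle b,\,q'_s\big(x(o)+\hat G'_oa'_s\xi_s(x)\big)\big\rangle=\big\langle b,\,q'_s(1+\hat G'_o\hat\Sigma'_s)\,\xi_o(x)\big\rangle.\tag{4.6}$$
Here $\xi_o(x)=x(o)+g'_{\bar s}a'_sx(s)$, and the second equality follows from (2.3).

Since $u$ is real, $q'_su(o)=\operatorname{Im}(a'_s\xi_s(u))$. So $\beta(u)$ is a bounded real-linear function of $\hat\xi_s(u)$. By (4.5),
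$$f:=\mathbb E[\beta(u)\mid Y_e]\approx\mathbb E[\beta(u)\mid Y_\Lambda].$$

Now expand the second expression in (4.6) in the orthonormal coordinates of (4.2). The result is a sum of interior terms and of functionals $\beta_y$ of $\xi_y$, over the leaves $y\ne s$. By Lemma 3.5(2), whose conclusion persists under small perturbations, $\|\beta_y(w)\|_2\le C\theta^R$ for some $\theta<1$. The interior terms are $\approx0$ by (4.1). So (4.5) and Cauchy–Schwarz give
$$f\approx\sum_{y\ne s}f_y,\qquad f_y=\mathbb E[\beta_y(u)\mid Y_{e_y}],\qquad\|f_y\|_2\le C\theta^R.$$

Condition on $u$, and let the superscript $\ge2$ denote projection onto the Wiener chaoses of degree at least two in $w$. If $r_y$ is the largest canonical correlation of $w_e$ and $w_{e_y}$, then
$$\big|\mathbb E\,\overline{f^{\ge2}}f_y^{\ge2}\big|\le r_y^2\,\|f^{\ge2}\|_2\|f_y\|_2.$$
Haagerup's inequality [Ha] gives $\sum_{|x|=R}|\langle a,x\cdot a'\rangle|^2\le(R+1)^2$ for unit vectors in any multiple of the regular representation. Apply it to orthonormal bases of the functionals on the edges. This gives $\sum_yr_y^2\le Cm^2R^2$. Therefore
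$$\|f^{\ge2}\|_2\le C\theta^Rm^2R^2+O(\eta^c),\qquad\text{that is,}\quad f^{\ge2}\approx0.\tag{4.7}$$

Call a functional *good* if it is a real linear combination of real and imaginary parts of functionals (4.6). Good functionals satisfy (4.7). As $\eta\to0$, each converges in $L^2(\nu)$ to the analogous unprimed functional $\beta_0$.

These limits are dense among linear functionals in the norm of $\operatorname{Im}\hat G(E)$, and hence in $L^2(\nu)$. Indeed, suppose they all annihilate a real $v\in\mathcal H_E$. Put $\xi=v(o)+g_{\bar s}a_sv(s)$ and $\xi'=(1+\hat G_o\hat\Sigma_s)\xi$. Injectivity of $q_s$ gives $p_s\xi'=0$. Then $\xi=(1-g_{\bar s}\hat\Sigma_s)\xi'=\xi'$, so
$$0=a_{\bar s}\xi=a_{\bar s}v(o)+\hat\Sigma_{\bar s}v(s).$$
The imaginary part gives $p_{\bar s}v(s)=0$, and then $p_sv(o)=0$ by (F2). So $v$ vanishes on a collar, and $v=0$.

**Step 5: conclusion.** It remains to show that $\beta_0(u)$ is Gaussian for each good $\beta$ with $\beta_0\ne0$. Normalize so that $\|\beta(w)\|_2=1$. Let $\pi_Y$ be the posterior law of $\beta(u)$ given $Y_e$, and let $\psi$ be its logarithmic Laplace transform.

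Shifting $Y_e$ by $a\,\mathcal N|_e\beta$ multiplies the likelihood by $e^{a\sqrt t\beta(u)}$. Therefore
$$f(Y_e+a\,\mathcal N|_e\beta)=\psi'(a\sqrt t).$$
For $|a|\le1$, this shift changes the law of the noise by a density bounded in $L^2$. By (4.7), with probability tending to one, $\psi(a\sqrt t)$ is bounded on $[-1,1]$ and lies within $O(\eta^c)$ of a quadratic polynomial $Q(a)$ with $Q(0)=0$.

The function $\int e^{a\sqrt t\,x}\,d\pi_Y(x)-e^{Q(a)}$ is analytic and bounded on the unit disc, and is $O(\eta^c)$ on its real diameter. By the two-constants theorem, each fixed derivative at $0$ is $O(\eta^{c'})$. Since $t^{-1}=\eta^{-o(1)}$, each fixed moment of $\pi_Y$ differs by $o(1)$ from the corresponding moment generated by $e^{Q(\cdot/\sqrt t)}$.

The mutual information between $u$ and $Y_e$ is at most $\frac t2\mathbb E|u|_e^2\le C/m$. By Pinsker's inequality, $\pi_Y$ converges in probability to the law of $\beta_0(u)$. Its second moment is tight. Choose realizations along which all these statements hold and the second moment stays bounded. Along a subsequence the moments converge to those of a Gaussian law, so $\beta_0(u)$ is Gaussian. ∎

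## 5. The local law

Fix a generic $E$. Tree quantities are now evaluated at $E$, and $\rho=\rho(E)$.

Let $o_1,o_2,\dots$ be independent uniform vertices, called *roots*. A *local block* is the restriction of $G$ or $G^{(\Lambda)}$ to a finite set, where both sets consist of vertices $o_ax$ with $x\in F$ fixed.

At fixed nonreal $z$, local blocks converge to their values on disjoint trees. Choose $\eta_n\to0$ so slowly that $n\eta_n\to\infty$ and the following hold at $z_0=E+i\eta_n$.

- Local blocks converge in mean to the tree values at $E$.
- For each local block $B$, the quantity $\mathbb E\operatorname{tr}(\Theta\operatorname{Im}B\,\Theta)$ is bounded.
- $n^{-1}\mathbb E\operatorname{Tr}\operatorname{Im}R(z_0)\to\pi\rho$.

One sequence $\eta_n$ works for all $E$ in a compact subset of $\mathcal U$.

Let $z_t$ be an independent planar Brownian motion started at $z_0$. Its exit point $E_*\in\mathbb R$ has the Cauchy distribution with centre $E$ and scale $\eta_n$. The whole path up to the exit tends to $E$ in probability.

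Let $K_n\to\infty$ with $K_n=o(n\eta_n)$. Let $\mathfrak t_*$ be the first time that $\operatorname{Im}z_t=K_n/n$ or $|z_t-E|=1$.

**Lemma 5.1.**

1. *Each local block is tight in operator norm, uniformly along the path up to its exit.*
2. *For fixed $x,y\in F$, $\ \sup_{t\le\mathfrak t_*}\|G(o_1x,o_2y;z_t)\|\to0$ in probability.*

*Proof.* (1) For a local block $B$, put $M(z)=\Theta(B(z)-\operatorname{Re}B(z_0))\Theta$. By (F3) this is trace class, and $\operatorname{Im}M\ge0$. Hence
$$|\det(1-iM)|^2=\det(1+2\operatorname{Im}M+M^*M)\ge1+\|M\|_{HS}^2.$$
So $\log|\det(1-iM)|$ is nonnegative and harmonic. At $z_0$ it is at most $\operatorname{tr}\operatorname{Im}M(z_0)$. The maximal inequality shows that $\sup_t\|M(z_t)\|_{HS}$ is tight. Since $\Theta^{-1}$ is compact, (1) follows.

(2) The spectral theorem and the boundedness of $\gamma$ on $H^1$ give, for $|z-E|\le1$,
$$\sum_{v'}\|G(v,v';z)-G(v,v';z_0)\|_{HS}^2\le C\left(\frac{\operatorname{tr}\operatorname{Im}G(v,v;z)}{\operatorname{Im}z}+\frac{\operatorname{tr}\operatorname{Im}G(v,v;z_0)}{\eta_n}\right).$$
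By optional stopping, the martingale $G(o_1x,o_2y;z_t)-G(o_1x,o_2y;z_0)$ has mean square $O(1/K_n)$ at $\mathfrak t_*$. Apply Doob's inequality. ∎

**Proposition 5.2 (local law).** *For all $a,b$, $\ G(o_a,o_b;E_*+iK_n/n)\to\delta_{ab}\hat G_o$ in probability.*

*Proof.* The laws of $z_{\mathfrak t_*}$ and $E_*+iK_n/n$ differ by $o(1)$ in total variation. So it suffices to prove that $\Phi_{\mathfrak t_*}\to0$, where
$$\Phi_t=\frac1n\sum_v\min\big(1,\|G(v,v;z_t)-\hat G_o\|\big).$$
Take a small $\varepsilon_0$ and an independent $\varepsilon$, uniform in $[\varepsilon_0/2,\varepsilon_0]$. Let $\mathfrak t(\varepsilon)$ be the minimum of $\mathfrak t_*$ and the first time that $\Phi_t\ge\varepsilon$. We show that $\Phi_{\mathfrak t(\varepsilon)}\to0$. This forces $\mathfrak t(\varepsilon)=\mathfrak t_*$ with probability tending to one.

Pass to a subsequence along which the empirical law of the array $(G(vx,vy;z_{\mathfrak t(\varepsilon)}))_{x,y}$ converges in distribution to a random invariant law $\nu$. Since $\Phi_0\to0$,
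$$\int\min(1,\|G(o,o)-\hat G_o\|)\,d\nu\le\varepsilon_0.\tag{5.1}$$
By Lemma 5.1(1), the identities (2.2) pass to the limit.

**Step 1: different leads decouple.** Let $\Lambda\ni o$ be a finite subtree with a lead $(x,xs)$. The *switching* at this lead exchanges the $s$-neighbours of $o_1x$ and $o_2x$. Outside an event of probability $o(1)$, it is a measure-preserving involution. We mark switched quantities with a tilde.

The switching leaves the complement of $o_1\Lambda\cup o_2\Lambda$ unchanged. It therefore conjugates the self-energy of this union by the transposition of the two leads. By Lemma 5.1, that self-energy is asymptotically block diagonal over the two roots, both before and after the switching. So the entries joining the switched lead to any other lead tend to zero.

Thus, under $\nu$, every $\Sigma^\Lambda$ is diagonal over the leads. Write $\Sigma^{\{o\}}=\bigoplus_s\Sigma_s$.

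**Step 2: the $\Sigma_s$ are independent under $\nu$.** Take $\Lambda=\{o\}$. The identity $\tilde G-G=-G(\tilde H-H)\tilde G$ and Lemma 5.1(2) show that the switching changes $G$ near any further root by $o(1)$, uniformly for $t\le\mathfrak t_*$. So for some $\delta_n\to0$, with probability tending to one, $\sup_t|\tilde\Phi_t-\Phi_t|\le\delta_n$. On this event,
$$\mathfrak t(\varepsilon-\delta_n)\le\tilde{\mathfrak t}(\varepsilon)\le\mathfrak t(\varepsilon+\delta_n).$$

If $M$ is a Hilbert-space-valued martingale bounded by $L$, orthogonality of increments gives
$$\int\mathbb E\|M_{\mathfrak t(\varepsilon+\delta_n)}-M_{\mathfrak t(\varepsilon-\delta_n)}\|^2\,d\varepsilon\le2\delta_nL^2.$$
Apply this and Doob's inequality to the increments of local blocks, stopped when their Hilbert–Schmidt norm reaches $L$. Then let $L\to\infty$, using the proof of Lemma 5.1(1). Local blocks at the times $\mathfrak t(\varepsilon)$ and $\tilde{\mathfrak t}(\varepsilon)$ differ by $o(1)$ in probability.

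Hence, in the limit, the switching fixes $\nu$, exchanges $\Sigma_s(o_1)$ with $\Sigma_s(o_2)$, and preserves the joint law. Given $\nu$, the data at the two roots are independent samples from $\nu$. So $\Sigma_s$ is independent of $(\Sigma_t)_{t\ne s}$ under $\nu$.

**Step 3: $\operatorname{Im}G$ is constant under $\nu$.** Sample a real Gaussian field on $[n]$ with covariance $\operatorname{Im}G(z_{\mathfrak t(\varepsilon)})$. By optional stopping, its squared norm has mean $O(n)$. By Lemma 5.1, its empirical law converges to the mixture $\int N(0,\operatorname{Im}G)\,d\nu$.

Optional stopping and Fatou's lemma give $\mathbb E\int\operatorname{Im}G\,d\nu\le\operatorname{Im}\hat G$. By (K), the covariance of the mixture is $c\operatorname{Im}\hat G$ for some $c=c(\nu)$. By Proposition 4.1, the mixture is Gaussian. A mixture of centred Gaussians is Gaussian only if their covariance is constant. So
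$$\operatorname{Im}G(o,o)=c\,\mathsf C\qquad\nu\text{-almost surely}.$$
For small $\varepsilon_0$, (5.1) gives $c>0$.

**Step 4: the $\Sigma_s$ are constant under $\nu$.** Put $B=G(o,o)^{-1}=a_0-\bigoplus_s\Sigma_s$. Step 3 says that
$$c\,B\mathsf CB^*=\bigoplus_s\operatorname{Im}\Sigma_s.$$
In particular, each $\operatorname{Im}\Sigma_t$ is injective and so has dense range.

By Step 2, the same identity holds after $\Sigma_s$ is replaced by an independent copy $\Sigma_s'$. Subtracting the $(s,t)$ blocks of the two identities, for $t\neq s$, gives
$$(\Sigma_s-\Sigma'_s)\,p_sG(o,o)p_t\,\operatorname{Im}\Sigma_t=0.$$
The middle factor also has dense range, because its transpose is injective. Indeed, suppose $Bu\in\mathfrak h_s$ and $p_tu=0$. Then $p_ta_0u=0$, so the solution in $P$ with boundary value $u$ has zero Cauchy data on $C_t$, and $u=0$.

Hence $\Sigma_s=\Sigma_s'$, so $\Sigma_s$ is constant.

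**Step 5.** Let $g_s'$ be the limit of $G^{(o)}(s,s)$. Since $\Sigma^{\{o,s\}}$ is diagonal, Schur complements and the invariance of $\nu$ give
$$\Sigma_s=a_sg'_sa_{\bar s},\qquad g_s'=\Big(a_0-\sum_{t\ne\bar s}\Sigma_t\Big)^{-1}.$$
So $(g_s')$ solves (2.3). By (5.1) it is within $O(\varepsilon_0)$ of $(g_s)$. For small $\varepsilon_0$, Lemma 3.1(2) gives $g'_s=g_s$. Thus $G(o,o)=\hat G_o$ under $\nu$, and $\Phi_{\mathfrak t(\varepsilon)}\to0$. ∎

## 6. The microscopic limit

Keep $E$ generic, and put $x_j=n\rho(\lambda_j-E_*)$.

**Proposition 6.1.** *The point process $\sum_j\delta_{x_j}$ converges in law to $\mathrm{Sine}_1$.*

*Proof.* Let $e_j$ be a real orthonormal eigenbasis. Attach to $x_j$ the *mark* $\psi_j=\sqrt{\pi\rho n}\,\gamma e_j$.

**Step 1: a stationary marked limit.** A shift of size $O(1/n)$ changes the density of $E_*$ by a factor $1+o(1)$, uniformly. So for $f\in C_c(\mathbb R)$,
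$$\mathbb E\sum_jf(x_j)\to\int f,\qquad\mathbb E\sum_jf(x_j)\,\psi_j(o_1x)\otimes\psi_j(o_1y)\to\Big(\int f\Big)\operatorname{Im}\hat G(x,y).\tag{6.1}$$
The semigroup property of Poisson kernels gives, for $1\le L\le n\eta_n$,
$$\mathbb E\sum_j\frac{1+\|\Theta\psi_j(o_1)\|^2}{x_j^2+L^2}\le\frac CL.\tag{6.2}$$

Pass to a subsequence along which the following converge jointly in distribution:

- the points in each bounded window, the joint empirical law of their marks, and their marks at three roots;
- the restrictions to those roots of $G(E_*)$ and of $G(E_*+iK/n\rho)$, for $K\in\mathbb N$.

Call the latter limits $W$ and $W_K$. They act on $\mathfrak h^3$, where we also write $\hat G_o$ and $\mathsf C$ for $\hat G_o\otimes I_3$ and $\mathsf C\otimes I_3$.

The limiting marked process is stationary, and its points have intensity at most one. By Proposition 5.2 and a diagonal argument, $W_K\to\hat G_o$ in probability as $K\to\infty$. By (6.2), with $\psi_j\in\mathfrak h^3$ now denoting the marks at the roots,
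$$\operatorname{Im}W_K=\frac1\pi\sum_j\frac K{x_j^2+K^2}\,\psi_j\otimes\psi_j,\tag{6.3}$$
$$W=\operatorname{Re}\hat G_o+\lim_{K\to\infty}\sum_jc_j^K\,\psi_j\otimes\psi_j,\qquad c_j^K=\frac1\pi\Big(\frac1{x_j}-\frac{x_j}{x_j^2+K^2}\Big).\tag{6.4}$$
The limit in (6.4) is in probability.

**Step 2: the marks are independent Gaussians.** Apply (6.1), Fatou's lemma and (K) to complex linear combinations of the marks in a window. Their limiting empirical second moments have the form $\Gamma_{jl}\operatorname{Im}\hat G$, for a random real symmetric matrix $\Gamma$. Orthonormality of the $e_j$, Fatou's lemma and $\tau(K_E)=\pi\rho$ give $\Gamma\le I$.

By Proposition 4.1, the joint empirical law is Gaussian. It is centred, because a nonzero mean would give an invariant kernel of rank one, contrary to (K).

By stationarity, the expectation of (6.3) is $\kappa_0\mathsf C$ for every $K$, where $\kappa_0$ is the intensity of $\sum_j\Gamma_{jj}\delta_{x_j}$. Since $\operatorname{Im}W_K\to\mathsf C$, Fatou's lemma gives $\kappa_0\ge1$. The points have intensity at most one, so every $\Gamma_{jj}$ equals $1$. Hence $\Gamma=I$.

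Thus, given the points, the $\psi_j$ are independent with law $N(0,\mathsf C)$.

Let $\phi_1,\dots,\phi_N\in\mathfrak h^3$ be real and orthonormal for the form $\langle\phi,\mathsf C\phi'\rangle$. Such families exist for every $N$, because $\mathsf C$ is injective. The *corner* of an operator $M$ is the matrix $(\langle\phi_a,M\phi_b\rangle)_{a,b}$. The corner of $W-\operatorname{Re}\hat G_o$ is
$$\Xi_N=\lim_{K\to\infty}\sum_jc_j^K\,y_jy_j^T,\tag{6.5}$$
where the $y_j$ are independent standard Gaussian vectors in $\mathbb R^N$. Its law $\mu_N$ does not depend on the family and is $O(N)$-invariant. By (6.3) the process is almost surely nonempty, so the diagonal entries of $\Xi_N$ have no atoms.

**Step 3: unitary invariance.** We show that the law of the symmetric unitary matrix
$$S_N=(\Xi_N+i)(\Xi_N-i)^{-1}$$
is invariant under $S\mapsto USU^T$ for every $U\in SU(N)$.

Switch the $s$-neighbours of $o_1$ and $o_2$. Let $\mathsf P$ exchange the corresponding two copies of $\mathfrak h_s$, and set
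$$V=\mathsf P(a_0\otimes I_3)\mathsf P-a_0\otimes I_3.$$
By (F2), $V$ is real, symmetric, compact and nonzero. By (2.2), the switching replaces $W$ by
$$\Psi(W)=\mathsf P\,W(1+VW)^{-1}\mathsf P.$$
The inverse exists in the limit because both Green functions are tight. Thus $\Psi(W)$ has the same law as $W$. Also $\Psi(\hat G_o)=\hat G_o$.

Put $A=\operatorname{Re}\hat G_o+c\,\mathsf C$. The operator $1+AV$ is invertible for $c=i$. By the analytic Fredholm theorem it is invertible for some real $c$, which we fix. Set
$$Z=W-A,\qquad Q=V(1+AV)^{-1},\qquad L=\mathsf P(1+AV)^{-1}.$$
Then
$$\Psi(W)-\Psi(A)=L\,Z(1+QZ)^{-1}L^T.\tag{6.6}$$

The compact symmetric operator $\mathsf C^{1/2}Q\mathsf C^{1/2}$ is nonzero, since $\mathsf C$ is injective. So there is a normalized $\phi_1$ with $Q\mathsf C\phi_1=\kappa\phi_1$ and $\kappa\ne0$. It is supported on the first two roots. Take $\phi_2,\dots,\phi_N$ supported on the third root. Then $Q'=Q-\kappa\,\phi_1\otimes\phi_1$ satisfies $Q'\mathsf C\phi_a=0$ for all $a$.

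Let $Z_1$ and $Z_2$ be the corners of $Z(1+Q'Z)^{-1}$ and $Z(1+QZ)^{-1}$. We identify the law of $Z_2$ and a symmetry of $Z_1$.

*The law of $Z_2$.* If $W$ is replaced by $\hat G_o$, then $Z=(i-c)\mathsf C$, and $Z_2$ becomes
$$\mathsf p+i\mathsf q:=\operatorname{diag}\Big(\frac{i-c}{1+\kappa(i-c)},\,i-c,\dots,i-c\Big).$$
By (6.6) and $\Psi(\hat G_o)=\hat G_o$, the vectors $\mathsf q_a^{-1/2}(L^T)^{-1}\phi_a$ are orthonormal for $\mathsf C$. The corner of $\Psi(W)-\operatorname{Re}\hat G_o$ in this family is
$$\Xi'=\mathsf q^{-1/2}(Z_2-\mathsf p)\mathsf q^{-1/2}.$$
So $\Xi'$ has law $\mu_N$. In particular $\kappa(Z_2)_{11}\ne1$ almost surely, which shows that $1+Q'Z$ is invertible.

*The symmetry of $Z_1$.* For $O\in O(N)$, put
$$\hat O=1+\sum_{a,b}(O-1)_{ab}\,\mathsf C\phi_a\otimes\phi_b.$$
Then $\hat O\mathsf C\hat O^T=\mathsf C$, so by (6.4) the operator $\hat OZ\hat O^T$ has the law of $Z$. Also $\hat O^TQ'\hat O=Q'$. Hence the law of $Z_1$ is $O(N)$-invariant.

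Finally, $Z_2=Z_1(1+\kappa E_{11}Z_1)^{-1}$, where $E_{11}$ is the matrix unit. So $\Xi'$ is obtained from $Z_1+cI$ by a real Möbius transformation acting in the first coordinate only. This transformation fixes $i$, and it moves $\infty$ because $\kappa\ne0$. After the Cayley transform it is therefore $S\mapsto DSD$, where $D=\operatorname{diag}(e^{i\vartheta},1,\dots,1)$ and $e^{2i\vartheta}\ne1$.

Thus the law of $S_N$ is invariant under both $O(N)$ and $DO(N)D^{-1}$. The Lie algebra of the latter group lies in $\mathfrak{su}(N)$ but not in $\mathfrak{so}(N)$. Since $SO(N)$ acts irreducibly on $\mathfrak{su}(N)/\mathfrak{so}(N)$, the two groups generate a group containing $SU(N)$.

**Step 4: recovering the points.** Split (6.5) at $|x_j|=L$. The outer part is
$$\sum_{|x_j|>L}\frac{y_jy_j^T-I}{\pi x_j}+b_LI,$$
where $b_L$ is a finite random scalar independent of $N$. Given the points, the displayed sum divided by $N$ has mean square Hilbert–Schmidt norm at most $C\sum_{|x_j|>L}x_j^{-2}$. This tends to $0$ as $L\to\infty$.

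The finitely many remaining vectors $y_j/\sqrt N$ are asymptotically orthonormal. So, away from $0$, the eigenvalues of $\Xi_N/N$ converge to the numbers $1/(\pi x_j)$.

If $e^{i\vartheta_l}$ are the eigenvalues of $S_N$, then those of $\Xi_N$ are $\cot(\vartheta_l/2)$. Hence
$$\sum_l\delta_{N\vartheta_l/2\pi}\longrightarrow\sum_j\delta_{x_j}\qquad(N\to\infty).$$

The group $SU(N)$ acts transitively on the symmetric unitary matrices of a given determinant. So if $\omega$ is independent and uniform on $[0,1]$, then $e^{2\pi i\omega/N}S_N$ has exactly the law $\mathrm{COE}(N)$. It follows that $\sum_j\delta_{x_j+\omega}$ is $\mathrm{Sine}_1$. By stationarity, so is $\sum_j\delta_{x_j}$. ∎

## 7. Proofs of the theorems

We use one further known fact: **$\mathsf N$ takes integer values off the spectrum of $\hat X$.** The spectral projection below a gap lies in $C_r^*(F)\otimes\mathcal K$ [BrS], and projections in this algebra have integer trace [PV]. Hence at most $\mathsf N(\Lambda)+1$ gaps meet $[0,\Lambda]$, and the spectrum is a locally finite union of intervals and points.

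### Proof of Theorem 1

If $\lambda_*$ were isolated in the spectrum, it would be a simple eigenvalue with a positive, and hence $F$-invariant, $L^2$ eigenfunction. This is impossible. So the spectrum contains an interval, and $\mathcal U\ne\emptyset$.

Let $E$ be uniform in $I$. The law of $E_*$ tends to the uniform law on $I$ in total variation, and $\rho(E_*)/\rho(E)\to1$ in probability. Almost every $E$ is generic. So Proposition 6.1 and dominated convergence show that the expectation of the left side of (1.1) converges to the right side.

Let $M_n$ be the law of the configuration in (1.1), conditional on $\sigma$. We have shown that $\mathbb EM_n$ converges to the law of $\mathrm{Sine}_1$, so the random measures $M_n$ are tight. The map $E\mapsto E+x/(n\rho(E))$ asymptotically preserves Lebesgue measure on $I$. Hence every limit of $M_n$ is almost surely translation invariant.

The law of $\mathrm{Sine}_1$ is ergodic, so it is an extreme point of the set of translation-invariant laws. Every limit of $M_n$ therefore equals it almost surely. This proves (1.1).

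The mean intensities converge to one, which is the intensity of the limit. So the numbers of points in bounded windows are uniformly integrable, and the Palm distributions converge. Subdividing $I$ into intervals on which $\rho$ is nearly constant gives the statement about spacings. ∎

### Proof of Theorem 2

Write $X$ topologically as the double of a planar surface with $r+1$ boundary curves. Folding one half onto the other gives a surjection $\pi_1X\to F$. Its kernel comes from a cut system, namely the doubles of $r$ arcs that cut the planar surface into a disc.

Precompose the folding map with the $k$th power of the Dehn multitwist along the boundary curves. This again corresponds to a cut system. A nontrivial curve contained in one half has nontrivial image. Any other nontrivial curve maps to a sequence of essential arcs, alternating with loops that wind $k$ times around boundary curves. By Baumslag's lemma [Ba], its image is nontrivial for large $k$. Only finitely many closed geodesics have length below a given bound, so the systoles of the covers $\hat X_k$ tend to infinity.

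These cut systems are eventually non-Fuchsian. Indeed, a Fuchsian one gives an orientation-reversing isometry $\iota$ of $X$ with a fixed point $p$, such that $\alpha^{-1}\iota_*(\alpha)\in\pi_1\hat X$ for all $\alpha\in\pi_1(X,p)$. Loops of length at most $2\operatorname{diam}X$ generate $\pi_1(X,p)$, and $\iota_*$ is not the identity. So the systole of $\hat X$ is then at most $4\operatorname{diam}X$.

As the systole grows, $\mathsf N_k$ converges locally uniformly to $\operatorname{Area}(X)$ times the Plancherel distribution function of $\mathbb H^2$. That function is continuous, and it is strictly increasing on $[1/4,\infty)$. So the gaps in $[1/4,\Lambda]$ have lengths tending to zero, while their number stays bounded. This proves (1).

For (2), choose cut systems with systole tending to infinity such that finitely many compact intervals in $\mathcal U$ cover all but measure $1/k$ of $[1/4,k]$. For fixed $k$, the cover $X_n$ is connected with probability tending to one, converges locally to $\hat X_k$, and satisfies Theorem 1. Choose $n_k$ large and $Y_k$ a suitable realization of $X_{n_k}$, diagonally over a countable determining family of intervals and test functions. Set $\varrho_k=n_k\rho_k$ on the chosen intervals and $\varrho_k=1$ elsewhere. ∎
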